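\documentclass{amsproc}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}
\newtheorem{construction}{Construction}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\cF{{\mathcal F}}
\def\fg{{\mathfrak g}}
\def\bi{{\mathbf i}}
\def\bj{{\mathbf j}}
\def\bu{{\mathbf u}}
\def\bv{{\mathbf v}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Fibrations, Coxeter diagrams and flag manifolds]{Fibrations, Coxeter diagrams and a birational characterization of flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any collection of rational fibrations by curves on a complex variety $Z$ has a Coxeter diagram, which records the dimensions of the loci swept out by two fibrations at a time. If the fibrations connect $Z$ and the Coxeter group is finite, then $\dim Z$ is at most the number of reflections. We prove that, when the diagram is connected and has at least three nodes, equality holds only for the complete flag manifolds of simple algebraic groups, up to generically finite covers and finite quotients. Nothing is assumed on the singularities, the completeness or the positivity of $Z$, nor on the genus of the curves. We deduce this from a homogeneity theorem for fibrations with fibers of any dimension, which is a birational analogue of Tits' theorem on spherical buildings of rank at least three.
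\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The conjecture of Campana and Peternell \cite{CP} predicts that Fano manifolds with nef tangent bundle are rational homogeneous. Behind it lies a more general problem: to construct a transitive group out of families of subvarieties, when no automorphism is given in advance.

Mu\~noz, Occhetta, Sol\'a Conde and Watanabe \cite{MOSW} studied this problem for Fano manifolds $X$ with nef tangent bundle all of whose elementary contractions are smooth $\P^1$-fibrations. They attached to $X$ the Dynkin diagram of a semisimple group $G$, bounded $\dim X$ by $\dim G/B$ using chains of fibers, and proved that $X\cong G/B$ in type $A$. Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW} then treated all types, without the nefness assumption, and Grojnowski and Shepherd-Barron \cite{GSB} extended their theorem to projective schemes over any base. A proof of the Campana--Peternell conjecture over $\C$ has recently been announced by Jiang and Li \cite{JL}.

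All these results depend on complete families of rational curves with no degenerate members. In this paper we show that, in rank at least three, the group can be recovered from a count of dimensions at the generic point.

Let $Z$ be an irreducible complex variety, and let $\pi_i:Z\dashrightarrow Z_i$, $i=1,\dots,n$, be distinct dominant rational maps whose general fibers are irreducible curves; here two maps are distinct if the subfields $\C(Z_i)\subset\C(Z)$ are. We say that they {\it connect} $Z$ if $\bigcap_i\C(Z_i)=\C$. The integers
\begin{equation}\label{eq:mij}
m_{ij}:=\trdeg\big(\C(Z)\,/\,\C(Z_i)\cap\C(Z_j)\big)
\end{equation}
form a Coxeter matrix, so they define a Coxeter diagram and a Coxeter group $W$. For the elementary contractions $G/B\to G/P_i$ of a complete flag manifold, $W$ is the Weyl group of $G$.

\begin{theorem}\label{thm:curves}
Assume that the fibrations by curves $\pi_1,\dots,\pi_n$ connect $Z$, that $n\geq3$, and that $W$ is finite and irreducible. Then $\dim Z$ is at most the number of reflections of $W$. Equality holds if and only if there exist a simple adjoint group $G$ with Weyl group $W$, a finite subgroup $\Gamma\subset G$, and a dominant generically finite rational map
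$$Z\dashrightarrow \Gamma\backslash G/B$$
that sends the general fiber of each $\pi_i$ into the image of a fiber of $G/B\to G/P_i$. In particular, equality is impossible in types $H_3$ and $H_4$.
\end{theorem}

The inequality follows from the argument of \cite[Section 5]{MOSW}; the new part is the case of equality. If moreover two general points are joined by only one chain of each shortest type, then $Z$ is birational to $G/B$ (Corollary \ref{cor:birational}).

Theorem \ref{thm:curves} is a consequence of our main result, in which the fibers may have any dimension. We will say that a system of fibrations is {\it of type $W$} if its loci of chains satisfy the braid relations of $W$; for curves this is automatic. For finite $W$ this gives again a bound on the dimension of a variety connected by the fibrations, and we call the system {\it maximal} if the bound is attained (Definition \ref{def:type}). Two systems are {\it isogenous} if they correspond under a generically finite correspondence.

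\begin{theorem}\label{thm:main}
Let $W$ be a finite irreducible Coxeter group of rank at least three. Every maximal system of fibrations of type $W$ is isogenous to a homogeneous one, that is, to a system of the form $(G/B\to G/P_i)_i$, where $G$ is a connected algebraic group and $B\subset P_i$ are closed connected subgroups.
\end{theorem}

Here $G$ need not be semisimple. Besides complete flag manifolds, the examples include certain partial flag manifolds, jet spaces of flag manifolds, and systems of types $H_3$ and $H_4$ (Remark \ref{rem:examples}). In rank two no statement like Theorem \ref{thm:curves} holds (Remark \ref{rem:sharp}).

The model for Theorem \ref{thm:main} is Tits' theorem that thick irreducible spherical buildings of rank at least three are Moufang \cite{T1,T2}; see \cite{KTV} for buildings of finite Morley rank. That theorem does not apply here, because our incidence relations hold only generically and our projections are multivalued. We borrow from \cite[4.1.2]{T1} the idea of looking for automorphisms that fix the rank two residues of a chamber, but we construct them in a different way. The pairs of points having the same projections to those residues form a new system of type $W$, and the dimension bound, applied to this system, shows that it is foliated by graphs of symmetries of $Z$. A construction of apartments in rank three shows that these symmetries generate a transitive group, which is algebraic by Hrushovski's group configuration theorem.

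Let us mention two other related results. Evans and Hrushovski \cite{EH} used the group configuration to coordinatize projective planes inside the geometry of algebraic dependence. In differential geometry, Yamaguchi \cite{Y} proved local rigidity for most differential systems having the symbol algebra of a rational homogeneous space. We make no assumption on the symbol.

Finally, we point out the limits of our results. Maximality is a hypothesis, which we do not derive from positivity, so we obtain no new case of the Campana--Peternell conjecture. The proofs need characteristic zero, and say nothing about the version of that conjecture considered in \cite{KW}. For fibers of dimension greater than one we prove homogeneity, but we do not list the groups that occur.

\section{Preliminaries}\label{sec:prelim}

All varieties are complex and irreducible, but not necessarily complete.

\subsection{Generic points and algebraic germs}\label{ssec:generic}

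We fix a countable algebraically closed field $k\subset\C$ over which the varieties and maps under consideration are defined. For tuples $a,b$ of complex points we write $\langle b\rangle$ for the algebraic closure of $k(b)$ in $\C$, and $\dim(a/b)$ for the transcendence degree of $k(a,b)$ over $k(b)$. The {\it locus} of $a$ over an algebraically closed subfield $L$ is the smallest $L$-variety containing $a$, and $a$ is a {\it generic point} of it over $L$. When no field is mentioned we mean $k$, and {\it independent} means algebraically independent. The generic points of a variety over a countable field are dense in the classical topology, and they are conjugate under the automorphisms of $\C$ fixing that field.

A germ of holomorphic map is {\it algebraic} if its graph lies in an algebraic variety of the same dimension. Algebraic germs are stable under composition, inversion and the implicit function theorem. They are the formal power series that are algebraic over the polynomial ring, so $\Aut(\C)$ acts on them.

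If $b$ is algebraic over $L(a)$, then the locus of $(a,b)$ over $L$ is \'etale, at $(a,b)$, over the locus of $a$. Hence it defines an algebraic germ $a\mapsto b$. This germ has constant rank, and its fiber through $a$ is open in the locus of $a$ over the algebraic closure of $L(b)$.

We will use the following form of the group configuration theorem.

\begin{theorem}[Hrushovski; see {\cite[Chapter 5, Theorem 4.5]{P}}]\label{thm:hrushovski}
Attach to each edge of a tetrahedron a tuple of transcendence degree $\delta$ over a countable algebraically closed field $L\subset\C$. Assume that on every face each edge is algebraic over the other two, and that any three edges not bounding a face are independent over $L$. Let $a,b,c$ be the edges of a face. Then, after replacing $L$ by a countable extension independent of the six tuples, there exist a connected algebraic group $G$ over $L$ and generic points $a',b',c'\in G$ with $a'b'=c'$, such that $a',b',c'$ have the same algebraic closures over $L$ as $a,b,c$, respectively.
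\end{theorem}

The next consequence follows an argument of Hrushovski and Pillay \cite{HP}.

\begin{corollary}\label{cor:localgroup}
A local complex Lie group whose multiplication is an algebraic germ is locally isomorphic, by an algebraic germ, to an algebraic group.
\end{corollary}

\begin{proof}
Take $a,b,x$ close to the identity, generic and independent over a field of definition. Theorem \ref{thm:hrushovski} applies to $a,b,ab,x,bx,abx$. It provides invertible algebraic germs $\alpha,\beta,\gamma$, at $a,b,ab$, with values in an algebraic group, satisfying $\alpha(ag)\beta(hb)=\gamma(aghb)$ for $g,h$ near $1$. Then $g\mapsto\alpha(a)^{-1}\gamma(agb)\beta(b)^{-1}$ is a local isomorphism.
\end{proof}

\subsection{Finite Coxeter groups}\label{ssec:coxeter}

We refer to \cite{BB} for the following facts. Let $W$ be a finite Coxeter group with generators $s_i$, $i\in D=\{1,\dots,n\}$, and Coxeter matrix $(m_{ij})$. Its diagram has no cycles. We denote by $w_J$ the longest element of the subgroup $W_J$ generated by $J\subset D$, we set $w_0=w_D$, and we define $i^*$ by $s_{i^*}=w_0s_iw_0$. The alternating word $(i,j,i,\dots)$ of length $m$ is denoted by $r_m(i,j)$.

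We say that $u$ is a {\it suffix} of $w$ if $\ell(w)=\ell(wu^{-1})+\ell(u)$. This happens if and only if every positive root made negative by $u$ is made negative by $w$. For $J\subset I$, the element $w_Iw_J$ makes negative exactly the positive roots of $W_I$ that are not roots of $W_J$. We set
$$v_J:=w_0w_J,\qquad\mbox{so that}\qquad w_0=w_{J^*}v_J.$$
If $l\notin J$, then $s_l$ is a suffix of $v_J$. If $j\in J$, then $v_Js_j=s_{j'}v_J$ for some $j'\in J^*$, and this element is longer than $v_J$.

\section{Systems of fibrations and their chains}\label{sec:systems}

\begin{definition}
A {\it system} is a variety $Z$ together with dominant rational maps $\pi_i:Z\dashrightarrow Z_i$, $i\in D$, whose general fibers are irreducible of dimension $d_i\geq1$. We call these the {\it $i$-fibers}, and we denote by $\cF_i$ the foliation that they define. Two systems are {\it isogenous} if some invertible algebraic germ between them identifies their foliations $\cF_i$, for every $i$.
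\end{definition}

Shrinking $Z$, we assume that it is smooth and that the $\pi_i$ are smooth morphisms with irreducible fibers.

\subsection{Loci of chains}

A {\it chain} of type $\bi=(i_1,\dots,i_r)$ is a sequence $(z_0,\dots,z_r)$ of points of $Z$ with $\pi_{i_t}(z_{t-1})=\pi_{i_t}(z_t)$ for all $t$. These chains form a smooth irreducible variety $Z_\bi$ of dimension $\dim Z+d(\bi)$, where $d(\bi)=\sum_td_{i_t}$. A chain is generic if and only if $z_0$ is generic and each $z_t$ is generic in the $i_t$-fiber of $z_{t-1}$ over the preceding points. Consecutive subchains and reverses of generic chains are generic.

We denote by $\Ch(\bi)\subset Z\times Z$ the closure of the set of pairs of ends $(z_0,z_r)$, and by $\Ch(\bi)_z$ its fiber over a point $z$ of the first factor. For generic $z$ this fiber is irreducible. Since a chain may repeat a point, $\Ch(\bj)\subset\Ch(\bi)$ for every subword $\bj$ of $\bi$.

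\begin{lemma}\label{lem:replace}
Assume that $\Ch(\bi)=\Ch(\bj)$. Given a generic chain of type $\bu\bi\bv$, replace its middle part by a generic chain of type $\bj$ with the same ends $x,y$, independent of the given chain over $k(x,y)$. The result is a generic chain of type $\bu\bj\bv$. In particular $\Ch(\bu\bi\bv)=\Ch(\bu\bj\bv)$.
\end{lemma}

\begin{proof}
A replacement exists because $(x,y)$ is generic in $\Ch(\bj)$. The two outer parts have transcendence degree $d(\bu)+d(\bv)$ over $k(x,y)$, hence also over the new middle part.
\end{proof}

By irreducibility, for every $J\subset D$ there is a largest one among the varieties $\Ch(\bi)$ with letters in $J$. We denote it by $E_J$.

\begin{lemma}\label{lem:quotient}
There is a dominant rational map $q_J:Z\dashrightarrow Q_J$ whose fiber through a generic point $z$ has closure $(E_J)_z$. Moreover $\C(Q_J)=\bigcap_{j\in J}\C(Z_j)$.
\end{lemma}

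\begin{proof}
Send $z$ to the Chow point of the closure of $(E_J)_z$ in a projective compactification of $Z$. If $(z,y)$ is generic in $E_J$, then $(E_J)_y\subset(E_J)_z$ by concatenation, and equality holds by dimension. Thus $q_J$ is constant on $(E_J)_z$. Conversely, $q_J(y)=q_J(z)$ implies $y\in(E_J)_y=(E_J)_z$. A rational function is constant on the general $j$-fibers, for all $j\in J$, if and only if it is constant on the general $(E_J)_z$, and the last assertion follows.
\end{proof}

We call the general fibers of $q_J$ the {\it $J$-classes}, and we denote their foliation by $\cF_J$. The system is {\it connected} if $E_D=Z\times Z$. In this case the ends of the chains of a suitable type that start at a generic point and stay close to it fill an open set. Hence, by Frobenius' theorem, the $\cF_i$ generate $T_Z$ under Lie brackets at a general point.

\subsection{The Coxeter diagram of a system}

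\begin{definition}\label{def:type}
Let $W$ be a finite Coxeter group. A system is {\it of type $W$} if, for all $i\neq j$, we have
$$\Ch(r_{m_{ij}}(i,j))=\Ch(r_{m_{ij}}(j,i)),$$
and $d_i=d_j$ whenever $m_{ij}$ is odd. By Lemma \ref{lem:replace} and Matsumoto's theorem, we may then define $\Ch(w)$ and $d(w)$, for $w\in W$, by using any reduced word. The system is {\it maximal} if it is connected and $\dim Z=d(w_0)$.
\end{definition}

By a chain {\it of type $w$} we will mean a chain whose type is a reduced word for $w$. Note that $d_i=d_j$ whenever $s_i$ and $s_j$ are conjugate. The proof of the next bound is the Coxeter monoid argument of \cite[Section 5]{MOSW}.

\begin{proposition}\label{prop:bound}
In a system of type $W$ we have $E_J=\Ch(w_J)$, so the $J$-classes have dimension at most $d(w_J)$. If the system is maximal, then $\dim\Ch(w)_z=d(w)$ for every $w$ and generic $z$; equivalently, a generic chain of type $w$ is algebraic over its ends.
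\end{proposition}

\begin{proof}
We have $\Ch(i,i)=\Ch(i)$. This relation and the braid relations transform every word in $J$ into a reduced one, which extends to a reduced word for $w_J$. So $E_J=\Ch(w_J)$. In the maximal case, extending a reduced word for $w$ to one for $w_0$ gives $d(w_0)=\dim Z\leq\dim\Ch(w)_z+d(w_0)-d(w)$.
\end{proof}

Consequently, in a maximal system the independence required in Lemma \ref{lem:replace} is automatic for reduced words, and a small deformation of a generic chain of type $w$ is determined by its ends.

\begin{lemma}\label{lem:curves}
Consider a system of distinct fibrations by curves, and define $m_{ij}$ by (\ref{eq:mij}). Then $\Ch(r_{m_{ij}}(i,j))=E_{\{i,j\}}$. In particular, if the associated Coxeter group $W$ is finite, the system is of type $W$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:quotient}, the $\{i,j\}$-classes have dimension $m_{ij}$. The dimension of $\Ch(r_m(i,j))$ grows by at most one when $m\geq1$ is increased by one. If it does not grow, this variety is unchanged by appending either letter, so it equals $E_{\{i,j\}}$.
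\end{proof}

\begin{remark}\label{rem:isogeny}
The Zariski closure of the graph of an isogeny carries a system, obtained by Stein factorization, whose generic chains map to generic chains of both factors. Hence the dimensions of the $\Ch(\bi)$ are invariant under isogeny. For systems of curves, so are the diagram and maximality.
\end{remark}

\begin{remark}\label{rem:examples}
By the Bruhat decomposition, a complete flag manifold is a maximal system. So is the manifold of flags of subspaces of dimensions $r,2r,\dots,nr$ in $\C^{(n+1)r}$, of type $A_n$ with $d_i=r^2$. Passing to the tangent bundle, or to a space of jets of curves, gives further examples. The embeddings of $H_3$ and $H_4$ in the Weyl groups $D_6$ and $E_8$ (see \cite{Mu}) make the corresponding complete flag manifolds, of dimensions $30$ and $120$, into maximal systems of types $H_3$ and $H_4$ with fibers $\P^1\times\P^1$.
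\end{remark}

\begin{remark}\label{rem:sharp}
By Lemma \ref{lem:curves}, any two fibrations by curves that connect a variety of dimension $m$ form a maximal system of type $I_2(m)$. Every $m\geq2$ occurs: on $\C^{m-1}\times\C$, with coordinates $(x,t)$, take the curves on which $x$ is constant, and the lines of direction $(1,t,\dots,t^{m-2})$ on which $t$ is constant.

Rigidity also fails just below the maximal dimension. Given general polynomials $f,g$ of large degree in three variables, consider on $\C^2\times\C\times\C^2$ the fibrations sending $(p,t,q)$ to $(f(p,t),t,q)$, $(p,q)$ and $(p,t,g(q,t))$. They form a connected system of type $A_3$ and dimension $5$, whose $\{1,2\}$-classes are given by the arbitrary two-parameter family of plane curves $f(p,t)=s$.
\end{remark}

\section{Apartments of rank three}\label{sec:apartments}

\begin{notation}
From now on $Z$ is a maximal system of type $W$, where $W$ is finite and irreducible of rank $n\geq3$.
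\end{notation}

Two generic points may be joined by several chains of a given type, so a closed sequence of braid moves need not return to the initial chain. In this section we show that coherent choices are nevertheless possible in rank three.

\begin{lemma}\label{lem:persp}
Let $l\in J\subset D$, and define $l'$ by $s_lw_J=w_Js_{l'}$. Let $x=(x_0,\dots,x_r)$ be a generic chain of type $s_lw_J$, and set $p=\pi_l(x_0)$, $p'=\pi_{l'}(x_r)$. Then $\dim(x/p,p')=d_l$, and $x$ is algebraic over each of $k(x_0,p')$ and $k(p,x_r)$. Thus the deformations of $x$ that fix $p$ and $p'$ are locally parametrized by the position of either end in its fiber.
\end{lemma}

\begin{proof}
Append a generic $l'$-step $x_{r+1}$. By Proposition \ref{prop:bound}, $x_0$ and $x_{r+1}$ are independent generic points of a $J$-class, so $\dim(x_0/p,p')=d_l$. The chain $x$ is algebraic over $k(x_0,x_{r+1})$, and $x_{r+1}$ is independent of $x$ over $k(p')$. Hence $x$ is algebraic over $k(x_0,p')$. The other assertion is symmetric.
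\end{proof}

Let $J\subset D$ have two or three elements. The walls of $W_J$ divide a circle or a sphere into chambers, and we denote by $-\Delta$ the chamber opposite to $\Delta$. A {\it configuration} on a set of chambers assigns a point $z_\Delta\in Z$ to each of them, in such a way that $\pi_l(z_\Delta)=\pi_l(z_{\Delta'})$ whenever $\Delta$ and $\Delta'$ share a side of type $l$. It transforms galleries into chains, and we call a gallery {\it generic} if its chain is. An {\it apartment} is a configuration on all the chambers for which every minimal gallery is generic.

\begin{lemma}\label{lem:rotate}
A configuration on all the chambers of $W_J$ is an apartment in each of the following cases:
\begin{enumerate}
\item $\sharp J=2$, and the two minimal galleries between some pair of opposite chambers are generic;
\item $\sharp J=3$, the chambers around each vertex form an apartment, and some minimal gallery between two opposite chambers is generic.
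\end{enumerate}
\end{lemma}

\begin{proof}
Call $\Delta$ good if all the minimal galleries from $\Delta$ to $-\Delta$ are generic. In case (2) it suffices for this that one of them is generic, by Matsumoto's theorem and Lemma \ref{lem:replace}. So a good chamber exists in both cases. Every minimal gallery extends to one between opposite chambers, hence it is enough to show that a neighbor $\Delta'$ of a good chamber $\Delta$ is good.

Let $p$ be the common image of $z_\Delta$ and $z_{\Delta'}$, and $p'$ that of $z_{-\Delta}$ and $z_{-\Delta'}$. Choose minimal galleries
$$(\Delta,\dots,-\Delta',-\Delta)\quad\mbox{and}\quad(\Delta,\Delta',\dots,-\Delta).$$
By the first one, $z_{-\Delta}$ is generic in the fiber over $p'$, over the chain $x=(z_\Delta,\dots,z_{-\Delta'})$. By the second one and Lemma \ref{lem:persp}, $z_{\Delta'}$ and $z_{-\Delta}$ have the same algebraic closure over $k(p,p')\subset k(x)$. Therefore $z_{\Delta'}$ is generic in the fiber over $p$, over $x$, and $(\Delta',\Delta,\dots,-\Delta')$ is generic. This finishes case (2). In case (1), exchanging $\Delta$ and $-\Delta$ shows that the other gallery between $\Delta'$ and $-\Delta'$ is generic as well.
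\end{proof}

\begin{construction}\label{con:half}
Let $I\subset D$ have three elements. Choose an edge $e$, of type $l\in I$, in the triangulated sphere of $W_I$. Let $M$ be the wall containing $e$, and $S$ one of the two hemispheres bounded by $M$. Take a general point $\epsilon\in e$, and sweep $S$ by the half great circles from $\epsilon$ to $-\epsilon$.

All but finitely many of these arcs define minimal galleries of type $s_lw_I$, from the chamber of $S$ with side $e$ to the one with side $-e$. Each of the remaining interior arcs passes through exactly one vertex, and there the gallery changes by a braid move. By convexity, every chamber is met during an interval of the sweep, so the chambers introduced by a move have not appeared before.

Assign a generic chain to the first gallery, and apply Lemma \ref{lem:replace} at each move. Every interior edge is crossed by some arc, so we obtain a configuration $\eta$ on $S$. All the galleries of the sweep are generic, and $\eta$ is algebraic over their common ends. By Lemma \ref{lem:rotate}(1), the chambers around each interior vertex form an apartment.

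For an edge $e'\subset M$ of type $i$, we set $p(e')=\pi_i(z_\Delta)$, where $\Delta\subset S$ is the chamber with side $e'$. Finally, we set $F=\langle p(e),p(-e)\rangle$, and we denote by $T$ the locus of $\eta$ over $F$.
\end{construction}

\begin{proposition}\label{prop:halves}
With the notation of Construction \ref{con:half}:
\begin{enumerate}
\item All the $p(e')$ are constant on $T$. For each chamber $\Delta\subset S$ with a side $e'\subset M$, the point $z_\Delta$ defines a dominant generically finite map from $T$ to the fiber over $p(e')$.
\item Let $\eta_0,\eta_1$ be independent generic points of $T$ over $F$. Placing $\eta_1$ on $S$, and the mirror image of $\eta_0$ on the other hemisphere, we obtain an apartment.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:persp}, $\dim T=d_l$. The first gallery of the sweep runs along one half of $M$. It is a concatenation of segments, one for each vertex on that half: the segment turns around the vertex, from the chamber on an edge $e'\subset M$ to the chamber on the next edge $e''\subset M$. Lemma \ref{lem:persp}, in rank two, says that the deformations of the chain of this segment that fix $p(e')$ and $p(e'')$ are locally parametrized by either end. Gluing them, we get a $d_l$-dimensional deformation of the whole chain, in which all these points $p(e')$ are fixed and the end of each segment is a local coordinate. By dimension, this family is open in the locus of the chain over $F$. The same argument applies to the last gallery and the other half of $M$, and (1) follows.

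By (1), the two halves in (2) glue to a configuration. Moreover, a point of one half that is adjacent to $M$ is generic in its fiber over the other half. So a generic gallery contained in one half remains generic when a step across $M$ is added at one end. Applied to the segments above, this shows, by Lemma \ref{lem:rotate}(1), that the chambers around each vertex of $M$ form an apartment. Applied to a gallery of the sweep, it gives a generic minimal gallery between opposite chambers. We conclude by Lemma \ref{lem:rotate}(2).
\end{proof}

\section{Homogeneity of maximal systems}\label{sec:main}

In this section we prove Theorem \ref{thm:main}. A {\it symmetry} is a local biholomorphism of $Z$ preserving every $\cF_i$. An {\it algebraic family of symmetries at $z$} is an algebraic germ $(a,x)\mapsto\varphi_a(x)$ at $(0,z)\in\C^r\times Z$, such that $\varphi_0$ is the identity and every $\varphi_a$ is a symmetry.

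\subsection{Projections}

Let $J\subset D$. Consider a generic chain of type $w_0$ that goes from $c$ to $y$ with type $w_{J^*}$, and then from $y$ to $z$ with type $v_J$. The point $z$ is generic in $Z$ over $\langle c\rangle$, and $y$ is algebraic over $k(c,z)$. Keeping $c$ fixed, we obtain an algebraic germ $\theta_J:z\mapsto y$. It is a submersion to the $J^*$-class of $c$, whose fiber through $z$ is open in $\Ch(v_J)_y$. We call it a {\it $J$-projection at $z$ with center $c$}.

For $J'\subset J$, the element $v_J$ is a suffix of $v_{J'}$. Replacing the chain from $c$ to $y$ by means of Lemma \ref{lem:replace}, we see that some $J'$-projection with center $c$ factors through $\theta_J$.

\begin{lemma}\label{lem:proj}
Near $z$, the differential $d\theta_J$ is injective on $\cF_J$ and vanishes on $\cF_l$ for $l\notin J$. For $j\in J$ it maps $\cF_j$ isomorphically onto $\cF_{j'}$, where $v_Js_j=s_{j'}v_J$.
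\end{lemma}

\begin{proof}
Since $\dim\Ch(v_Jw_J)_y=d(v_J)+d(w_J)$, the map $q_J$ is generically finite on $\Ch(v_J)_y$. This gives the injectivity.

For the rest, observe that if a generic chain of type $w_0$ from $c$ to $z$ ends with an $i$-step, then every point $x$ preceding $z$ is algebraic over $k(c,\pi_i(z))$. Indeed, $x$ is algebraic over $k(c,z)$, and independent of $z$ over $k(c,\pi_i(z))$.

If $l\notin J$, we may arrange that the chain from $y$ to $z$ ends with an $l$-step, so $\theta_J$ is constant along $\cF_l$. If $j\in J$, we first arrange that the chain from $c$ to $y$ ends with a $j'$-step $(x,y)$. We then replace the chain from $x$ to $z$, of type $s_{j'}v_J=v_Js_j$, by one ending with a $j$-step. It follows that $\pi_{j'}(y)=\pi_{j'}(x)$ is constant along $\cF_j$. Thus $d\theta_J(\cF_j)\subset\cF_{j'}$, and equality holds because $d_j=d_{j'}$.
\end{proof}

\begin{definition}\label{def:double}
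Write $D=J_1\cup J_2$, where $J_1\cap J_2=\{j\}$ and no edge of the diagram joins $J_1\setminus\{j\}$ to $J_2\setminus\{j\}$. A {\it double projection} at $z$ is a pair $\theta=(\theta_{J_1},\theta_{J_2})$ of projections at $z$ with the same center, such that one $\{j\}$-projection $\theta_j$ factors through both of them.
\end{definition}

The next statement is the source of all our symmetries.

\begin{proposition}\label{prop:extension}
Let $\theta$ be a double projection at $z$. There exists an algebraic family of symmetries $\varphi_a$ at $z$ such that $\theta\circ\varphi_a=\theta$, and $a\mapsto\varphi_a(z)$ is a local parametrization of the fiber of $\theta$ through $z$.
\end{proposition}

\begin{proof}
We first note two properties of $\theta$, valid at every point $x$ near $z$.

(a) {\it For every $l$, the subspace $d\theta(\cF_{l,x})$ depends only on $\theta(x)$.} For $l\neq j$ this is immediate from Lemma \ref{lem:proj}. For $l=j$, write $\theta_j=\rho_1\theta_{J_1}=\rho_2\theta_{J_2}$, and let $\cF_{j_1},\cF_{j_2}$ be the images of $\cF_j$ under the two projections. Each $d\rho_t$ maps $\cF_{j_t}$ isomorphically onto $\cF_{j^*}$. Hence $d\theta(\cF_{j,x})$ is the space of pairs $(u_1,u_2)\in\cF_{j_1}\times\cF_{j_2}$, at the point $\theta(x)$, with $d\rho_1(u_1)=d\rho_2(u_2)$.

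(b) {\it For all $l,l'$, the map $d\theta$ is injective on $\cF_{\{l,l'\}}$.} If both indices lie in $J_1$, or both in $J_2$, this is part of Lemma \ref{lem:proj}. Otherwise $m_{ll'}=2$, so $\cF_{\{l,l'\}}=\cF_l\oplus\cF_{l'}$, and each component of $d\theta$ is injective on one summand and zero on the other.

Since $\theta$ has constant rank, the pairs $(x,\tilde x)$ near $(z,z)$ with $\theta(x)=\theta(\tilde x)$ form a manifold. It is open in an irreducible variety $R\subset Z\times Z$, defined over $\langle c\rangle$, where $c$ is the center of $\theta$. We make $R$ into a system, taking as $l$-fibers the components of the general fibers of $(\pi_l\times\pi_l)|_R$. By (a) and (b), these have dimension $d_l$, and both projections $R\to Z$ map them dominantly to $l$-fibers. In particular, both projections send generic chains to generic chains.

The $\{l,l'\}$-classes of $R$ lie in the fibers of $q_{\{l,l'\}}\times q_{\{l,l'\}}$, so by (b) their dimension is at most $d(w_{\{l,l'\}})$. On the other hand, the chains of $R$ that start at a generic point and have either alternating type of length $m_{ll'}$ already sweep out this dimension, because their images in $Z$ do. Hence both alternating words define $E_{\{l,l'\}}$ on $R$. This shows that $R$ is a system of type $W$.

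By Proposition \ref{prop:bound}, the $D$-classes of $R$ have dimension at most $d(w_0)=\dim Z$. They dominate both factors, since $Z$ is connected. Therefore, near a generic point of $R$, they are graphs of local biholomorphisms. These are symmetries, because the classes are unions of $l$-fibers for every $l$.

Choose $\tilde z$ near $z$, generic over $\langle c,z\rangle$ in the fiber of $\theta$. Then $(z,\tilde z)$ is generic in $R$. For $a$ near $\tilde z$ in that fiber, let $\psi_a$ be the symmetry whose graph is the class through $(z,a)$. It preserves $\theta$, and it depends algebraically on $a$ by Lemma \ref{lem:quotient}. The family $\varphi_a=\psi_{\tilde z}^{-1}\circ\psi_a$ has the required properties.
\end{proof}

We now use apartments to find motions inside the fibers of a double projection.

\begin{proposition}\label{prop:root}
Let $I\subset D$ be a connected subdiagram with three nodes, and let $l\in I$. There exist a generic chain $\gamma$ of type $w_0$, from $c$ to $z$, a double projection $\theta$ at $z$ with center $c$, and a holomorphic family of chains $\gamma(t)$ from $c$ to $z(t)$, with $\gamma(0)=\gamma$, such that:
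\begin{enumerate}
\item $\theta(z(t))=\theta(z)$;
\item in some $l$-step $(x(t),x'(t))$ of $\gamma(t)$, the point $x(t)$ is constant and $x'(t)$ is not;
\item there is $w\in W_I$, involving all the letters of $I$, such that $(z,z(t))$ is a generic point of $\Ch(w)$ for some arbitrarily small values of $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Perform Construction \ref{con:half} with an edge $e$ of type $l$, and form an apartment from two halves $\eta_0,\eta_1$ as in Proposition \ref{prop:halves}. Let $\Delta$ be a chamber whose closure contains the pole of the hemisphere of $\eta_0$. In an irreducible root system a dominant root involves all the simple roots, so no vertex of $\Delta$ lies on $M$. Set $c_I=z_\Delta$ and $z=z_{-\Delta}$. Choose a generic chain of type $w_0w_I$ from a point $c$ to $c_I$, independent of the apartment over $k(c_I)$. Followed by any minimal gallery from $\Delta$ to $-\Delta$, it gives a generic chain of type $w_0$.

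Write $I=\{i_1,j,i_2\}$, with $j$ the middle node. The diagram of $W$ is a tree, so we may choose $J_1\ni i_1$ and $J_2\ni i_2$ as in Definition \ref{def:double}. Let $y_0,y_1,y_2$ be the points of the apartment from which the minimal galleries to $z$ have types $w_Is_j$, $w_Iw_{\{i_1,j\}}$ and $w_Iw_{\{i_2,j\}}$. Their chambers share a vertex with $\Delta$, hence they belong to $\eta_0$. For $r=1,2$ there is a generic chain of type $w_0$ passing successively through $c,c_I,y_0,y_r,z$.

By Section \ref{ssec:coxeter}, $w_Is_j$ is a suffix of $v_{\{j\}}$. We may therefore replace the common part from $c$ to $y_0$ so that it contains a point $b_0$ from which the remaining chain has type $v_{\{j\}}$. Similarly, $w_Iw_{\{i_r,j\}}$ is a suffix of $v_{J_r}$, which is a suffix of $v_{\{j\}}$. So we may replace the part from $b_0$ to $y_r$ so that it contains a point $b_r$ from which the remaining chain has type $v_{J_r}$. Then $b_0$ is algebraic over each $k(c,b_r)$, and $z\mapsto(b_1,b_2)$ is a double projection $\theta$. Moreover $b_r$ is algebraic over $k(c,y_r)$, hence over $k(c,\eta_0)$.

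Let $\gamma$ be the chain from $c$ to $c_I$, followed by a minimal gallery that crosses $M$ at $e$. Keep $c$ and $\eta_0$ fixed, and let $\eta_1$ move in $T$, with local parameter $t$. This defines $\gamma(t)$. Since $\eta_1$ is generic in $T$ over $\langle c,\eta_0\rangle$, the algebraic relations between $c,b_1,b_2$ and $z$ persist, which gives (1). Assertion (2) follows from Proposition \ref{prop:halves}(1).

Finally, choose a small $t$ such that $\eta_1(t)$ is generic in $T$ over $F(\eta_1)$. The halves $\eta_1$ and $\eta_1(t)$ form an apartment, in which $z$ and $z(t)$ sit on chambers that are mirror images in $M$. These chambers have no common vertex, so a minimal gallery between them uses all the letters of $I$. This gallery is generic, and (3) follows.
\end{proof}

\subsection{The group of symmetries}

The proof of the next lemma adapts the propagation of jets along Segre sets used in CR geometry, cf.\ \cite{BER}.

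\begin{lemma}\label{lem:finite}
Let $z\in Z$ be generic, and let $\fg_z$ be the Lie algebra of germs at $z$ of holomorphic vector fields preserving every $\cF_i$. There is an integer $\nu$ such that an element of $\fg_z$ is determined by its $\nu$-jet at $z$.
\end{lemma}

\begin{proof}
Fix $i$, and choose $j$ with $m_{ij}\geq3$. Since the word $(j,i)$ is reduced, $\cF_i\cap\cF_j=0$ at a general point $x$. So $\pi_i$ maps the germ at $x$ of the $j$-fiber to a germ of submanifold $C_x\subset Z_i$. Let $\sigma_r(x)$ be its $r$-jet at $\pi_i(x)$, a point of the bundle of $r$-jets of $d_j$-dimensional submanifolds of $Z_i$.

We claim that $\sigma_r$ is generically finite for large $r$. Otherwise a generic point $x$ lies on a positive dimensional subvariety of its $i$-fiber along which all the $\sigma_r$, and hence $C_x$, are constant. Then a generic chain of type $(i,j,i)$ is not algebraic over its ends. As this word is reduced, this contradicts Proposition \ref{prop:bound}.

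Choose $r$ that works for all $i$, so that the maps $\sigma_r$ are immersions near $z$. A field $\xi\in\fg_z$ projects to a field $\xi_i$ on $Z_i$, and $\sigma_r$ relates $\xi$ to the $r$-th prolongation of $\xi_i$. If the $(\mu+r)$-jet of $\xi$ vanishes at a point $x$, then so does that of $\xi_i$ at $\pi_i(x)$, and therefore the $\mu$-jet of $\xi$ vanishes along the local $i$-fiber of $x$. Consequently, if the $r\ell(w_0)$-jet of $\xi$ vanishes at $z$, then $\xi$ vanishes at the end of every chain of type $w_0$ that starts at $z$ and stays close to it. These ends fill an open set, so $\xi=0$.
\end{proof}

\begin{lemma}\label{lem:group}
Let $z\in Z$ be generic. There is a connected algebraic group $G$ acting locally near $z$, with faithful action of its Lie algebra, such that this action is an algebraic family of symmetries and contains every other algebraic family of symmetries at $z$.
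\end{lemma}

\begin{proof}
By Lemma \ref{lem:finite}, $\fg_z$ is finite dimensional, so it integrates to a local Lie group $\Lambda$ of symmetries. The logarithmic derivatives of an algebraic family lie in $\fg_z$, hence the family is given by a holomorphic germ $f:(\C^r,0)\to(\Lambda,1)$. Products and inverses of algebraic families are algebraic.

Let $\delta$ be the largest generic rank of such a germ $f$. Replacing $f(a)$ by $f(a_0)^{-1}f(a)$, for a general small $a_0$, and restricting to a linear slice through $a_0$, we may assume that $f$ is an immersion of rank $\delta$. For any algebraic family $g$, the germ $(a,b)\mapsto f(a)g(b)$ has constant rank $\delta$, so it has the same image as $f$. Thus the image of $f$ is a local subgroup containing every algebraic family.

By Lemma \ref{lem:finite}, the algebraic germ that sends $a$ to the $\nu$-jet of $f(a)$ at $z$ is an immersion. Hence the multiplication is algebraic in the coordinates $a$, and we conclude by Corollary \ref{cor:localgroup}.
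\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a generic point $z$, let $Y_z$ be the Zariski closure, in a fixed projective compactification of $Z$, of the local orbit of $z$ under the group of Lemma \ref{lem:group}. It is irreducible and has the dimension of that orbit. The maximality of the group gives $\sigma(Y_z)=Y_{\sigma(z)}$ for every $\sigma\in\Aut(\C/k)$. Thus $Y_z$ is defined over $k(z)$, and $z\mapsto Y_z$ is a rational map $f$, defined over $k$, from $Z$ to a Chow variety. If $x$ is a generic point of $Z$ lying in the local orbit of $z$, then $Y_z\subset Y_x$, so $f(x)=f(z)$ by dimension.

Let $l\in D$, and choose a connected subdiagram $I\ni l$ with three nodes. By Propositions \ref{prop:root}(1) and \ref{prop:extension}, the points $z(t)$ lie in the local orbit of $z$. By Proposition \ref{prop:root}(3), $f$ takes the same value at the two components of a generic point of $\Ch(w)$. As $\Ch(l)\subset\Ch(w)$, the map $f$ is constant on the general $l$-fibers. This holds for every $l$ and the system is connected, so $f$ is constant. Since $z\in Y_z$, we conclude that $\dim Y_z=\dim Z$, that is, $G$ is locally transitive.

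The orbit map $(G,1)\to(Z,z)$ is then an algebraic submersion. The inverse images of $z$ and of its $i$-fibers are local subgroups, each open in an algebraic subvariety. They are therefore the germs of closed connected subgroups $B\subset P_i$. The induced germ $G/B\to Z$ is algebraic and invertible, and by equivariance it carries the fibers of $G/B\to G/P_i$ to the leaves of $\cF_i$.
\end{proof}

\begin{remark}\label{rem:full}
Dividing by a finite normal subgroup, we may assume that $G$ acts faithfully on $G/B$. By Lemma \ref{lem:group} and homogeneity, every algebraic family of symmetries of $G/B$, at any point, consists of elements of $G$.
\end{remark}

\section{Classification of maximal systems of curves}\label{sec:curves}

In this section $d_i=1$ for all $i$. We take $G/B$ as in Remark \ref{rem:full}; by Remark \ref{rem:isogeny}, it is again maximal of type $W$. We enlarge $k$ so that $G$, $B$ and the $P_i$ are defined over it. By homogeneity, $\Ch(w)_x$ is irreducible of dimension $\ell(w)$ for {\it every} $x\in G/B$, and $g\Ch(w)_x=\Ch(w)_{gx}$.

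\begin{lemma}\label{lem:fix}
A connected subgroup of $G$ that preserves the divisors $\Ch(w_0s_j)_x$, for all $j\in D$, fixes $x$.
\end{lemma}

\begin{proof}
Distinct elements $w',w''$ of the same length define distinct varieties. Indeed, if $\Ch(w')=\Ch(w'')$, append to both a reduced word for $u=w'^{-1}w_0$. The second word then defines $\Ch(w_0)$ and has length $\ell(w_0)$, so it is reduced and $w''u=w_0$.

If $\ell(w)\leq\ell(w_0)-2$, then $w$ is covered in the Bruhat order by two distinct elements $w',w''$. By dimension, $\Ch(w)_x$ is an irreducible component of $\Ch(w')_x\cap\Ch(w'')_x$. By descending induction on the length, the subgroup preserves every $\Ch(w)_x$, including $\Ch(1)_x=\{x\}$.
\end{proof}

\begin{proposition}\label{prop:lines}
For every $l\in D$ we have $P_l/B\cong\P^1$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:root} to $G/B$, for some $I\ni l$. Let $H$ be the identity component of the subgroup of $G$ that preserves $\Ch(w_0s_j)_x$ for every $j\in D$ and every $x$ in the $j^*$-fiber of $c$.

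We first show that $H$ is unipotent. If $x$ lies in the $i^*$-fiber of $c$ and $j\neq i$, then $\Ch(w_0s_j)_x=\Ch(w_0s_j)_c$, because $w_0s_j$ has a reduced word beginning with $i^*$. So Lemma \ref{lem:fix} shows that $H$ fixes pointwise all the fibers through $c$. In particular $H$ is linear, as it acts faithfully with a fixed point. A torus in $H$ acts trivially on every $\cF_{i,c}$. The $\cF_i$ generate the tangent bundle under brackets, so the torus acts trivially on the tangent space at $c$, and is trivial. Hence $H$ is unipotent.

The symmetries $\varphi_a$ of Proposition \ref{prop:extension} lie in $G$, by Remark \ref{rem:full}, and we claim that they lie in $H$. For every $j$, some $\{j\}$-projection $\theta_j$ factors through $\theta$. Its fibers are open subsets of the divisors $\Ch(w_0s_j)_x$, where $x$ runs over a nonempty classically open subset of the $j^*$-fiber of $c$. The $\varphi_a$ preserve these divisors. This condition is Zariski closed in $x$, and the claim follows.

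We may thus write $z(t)=g(t)z$, with $g(t)\in H$ close to the identity. The chains $g(t)\gamma$ and $\gamma(t)$ are small deformations of $\gamma$ with the same ends, so they coincide. By Proposition \ref{prop:root}(2), the stabilizer of $x(0)$ in $H$ acts nontrivially on the $l$-fiber of $x(0)$. A smooth irreducible curve on which a unipotent group acts nontrivially and with a fixed point is isomorphic to $\P^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
The number of reflections is $\ell(w_0)$, so the inequality follows from Lemma \ref{lem:curves} and Proposition \ref{prop:bound}. If a map as in the statement exists, then $\dim Z=\dim G/B=\ell(w_0)$.

Conversely, assume that equality holds, and let $G/B$ be as above. By Proposition \ref{prop:lines}, the chains of type $w_0$ starting at a point of $G/B$ form an iterated $\P^1$-bundle, which dominates $G/B$. Hence $G/B$ is complete and rationally connected. Since $G$ acts faithfully, it is semisimple and adjoint, and $B$ is parabolic.

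As $P_i/B\cong\P^1$, the Levi diagram of $P_i$ is obtained from that of $B$ by adding one node not adjacent to it. The $P_i$ generate $G$, so the Levi diagram of $B$ is a union of components of the Dynkin diagram of $G$. By faithfulness it is empty. Thus $B$ is a Borel subgroup and the $P_i$ are the minimal parabolic subgroups. The order of the product of the $i$-th and $j$-th simple reflections is the dimension $m_{ij}$ of the $\{i,j\}$-classes. Therefore $W$ is the Weyl group of $G$, and $G$ is simple.

Next, every algebraic symmetry $\psi$ of $G/B$ is induced by an element of $G$. Indeed, we may assume that $\psi$ fixes the base point. By Remark \ref{rem:full}, it normalizes the local action of $G$. It then induces an automorphism of the Lie algebra of $G$ preserving those of $B$ and of each $P_i$. Such an automorphism is conjugation by an element $b\in B$. Now $b^{-1}\psi$ commutes with $G$ and has a fixed point, so it is the identity.

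Finally, the isogeny extends to a dominant rational map $\phi:\widetilde Z\dashrightarrow G/B$ on a finite Galois cover $\widetilde Z$ of $Z$. For a deck transformation $\sigma$, the maps $\phi\circ\sigma$ and $\phi$ differ locally by an algebraic symmetry, so $\phi\circ\sigma=g_\sigma\phi$ for a unique $g_\sigma\in G$. The $g_\sigma$ form a finite subgroup $\Gamma$, and $\phi$ descends to the required map $Z\dashrightarrow\Gamma\backslash G/B$.
\end{proof}

\begin{corollary}\label{cor:birational}
In the situation of Theorem \ref{thm:curves}, assume that, for every reduced word $\bi$ for $w_0$, two general points of $Z$ are joined by exactly one chain of type $\bi$. Then there is a birational map from $Z$ to a complete flag manifold $G/B$ that identifies the $\pi_i$ with its elementary contractions.
\end{corollary}

\begin{proof}
The hypothesis gives $\dim Z=\ell(w_0)$. We keep the notation of the last proof, and we may assume that the Galois group of $\widetilde Z$ is $\Gamma$. Since $\Gamma$ acts generically freely on each $G/P_l$, the general $l$-fibers of $\widetilde Z$ map birationally to those of $Z$. Hence $\widetilde Z_\bi\dashrightarrow Z_\bi$ has degree $|\Gamma|$, while $\widetilde Z\times\widetilde Z\to Z\times Z$ has degree $|\Gamma|^2$. So $|\Gamma|$ divides the degree of $Z_\bi\to Z\times Z$, and $\Gamma$ is trivial.

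It now suffices to show that $\phi:Z\dashrightarrow G/B$ is birational on the general fibers of every $\pi_l$, for then the chains of type $\bi$ starting at a general point $z$ correspond birationally to those starting at $\phi(z)$. Take independent generic points $p\in Z_l$ and $p'\in Z_{l^*}$, and let $C,C'$ be the smooth complete models of their fibers. By the uniqueness of chains, $\Ch(s_lw_0)$ induces an isomorphism $C\cong C'$. It covers the analogous isomorphism between the lines $\phi(C)$ and $\phi(C')$.

If $\phi|_C$ had degree greater than one, it would have a branch point $b$, corresponding to a branch point $b'$ of $\phi|_{C'}$. These points are algebraic over $k(p)$ and $k(p')$, respectively. Their loci $Y,Y'\subset G/B$ are therefore divisors, with $Y\times Y'\subset\Ch(s_lw_0)$. Hence $\Ch(s_lw_0)_y=Y'$ for every $y\in Y$. The stabilizer of this Schubert divisor is a maximal parabolic subgroup $P$, so $Y$ lies in a fiber of $G/B\to G/P$. This is impossible, since $\dim G/P\geq2$.
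\end{proof}

\end{document}
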